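# Almost sure unique continuation and posterior contraction for Bayesian data assimilation in log-normal media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study data assimilation for the operator $-\nabla\cdot(e^W\nabla\,\cdot)$, where $W$ is a Gaussian field of Matérn type with arbitrary smoothness $\nu>0$. For $\nu<1$ the coefficient is only Hölder continuous, and in dimension $d\ge3$ the classical theory of unique continuation does not apply. We prove that almost surely the operator satisfies the same subelliptic Carleman estimates as the Laplacian. This gives strong unique continuation, Hölder stability with an exponent that depends only on the geometry, and a polynomial contraction rate for finite element posteriors.

## 1. Introduction

In Bayesian data assimilation, a prior on the solution of a partial differential equation is updated with noisy measurements, often taken in a small part of the domain; see [27]. The theory of posterior consistency [23] shows in two steps that this update recovers the truth. The posterior concentrates on states that fit the data, and a *conditional stability estimate* carries this information to the unobserved region.

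Burman and Lu [9] developed this programme for finite element methods. Their model is unique continuation for the Laplacian, where the stability estimate is the three-ball inequality with some exponent $\theta$. For $N$ observations of a solution in $H^\alpha$, their posterior mean converges at the rate $N^{-\alpha\theta/(2\alpha+d)}$. The deterministic error analysis of [10] and the discrete Carleman estimates of [20] also take a continuous estimate as their input.

This input is missing for the standard random medium of uncertainty quantification, the log-normal conductivity $e^W$ with a Matérn field $W$ [11]. The common exponential covariance has smoothness $\nu=1/2$, and for $\nu<1$ the conductivity has no weak gradient. Unique continuation is classical for bounded measurable coefficients in the plane [1]. For $d\ge3$ the classical results need Lipschitz coefficients [4, 12], or a scalar coefficient in $W^{1,d}$ [29]. For matrix coefficients it fails in every Hölder class below Lipschitz [22, 25]. Homogenization gives three-ball inequalities in periodic media [3, 18], but only at large scales, and these do not imply uniqueness. We know of no published uniqueness theorem for rough log-normal media in dimension three.

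In this article we show that almost every such medium is stable, for every $\nu>0$ and in every dimension.

The difficulty is one of size. With Carleman parameter $n$, the estimate for the Laplacian tolerates relative perturbations of size $n^{-1/2}$, while the medium oscillates by $n^{-\nu}$ on one wavelength. For $\nu<1/4$ even the second order term of a perturbation series is too large. We therefore do not compare the operator with the Laplacian. We show that its regularized resolvent is close in norm to its own expectation, which is a Fourier multiplier. We never compute this multiplier: the positive commutator argument needs only that multipliers commute. The closeness is proved by induction on the regularization parameter $m$,

$$
\text{local resolvent bound at }m\ \Longrightarrow\ \text{concentration at }m\ \Longrightarrow\ \text{local resolvent bound at }n^{-\nu/4}m .
$$

The induction closes because the characteristic set has codimension two.

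Several ideas come from earlier work. Bourgain [8] showed that randomness improves operator bounds near a surface in frequency space, and Black, Drogin and Hernández [7] obtained such bounds from matrix concentration. Decompositions around the characteristic set are central in [15]. Sensitivity estimates [14] and the transfer of regularity between scales [5] come from homogenization. The role of codimension two is familiar from disordered Dirac operators [21]. The localization and commutator arguments follow Hörmander [17], and Appendix C uses weights of the kind introduced by Koch and Tataru [19].

### 1.1. Notations

Norms without a subscript are $L^2$ norms or operator norms on $L^2$. We write $B_r$ for a ball of radius $r$, $D=-i\nabla$ and $\langle D\rangle=(1-\Delta)^{1/2}$. A function is identified with the operator of multiplication by it. The constants $c,C>0$ may change from line to line. They are deterministic unless stated otherwise.

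### 1.2. Contribution and outline of the paper

Section 2 states the main results, almost sure Hölder stability (Theorem 2.2) and strong unique continuation (Theorem 2.3). Section 3 deduces a contraction rate for the finite element posterior. Section 4 proves the Carleman estimate on which these results rest. Appendices A and B collect the standard inequalities that we use, and Appendix C proves Theorem 2.3.

## 2. Problem setting and conditional stability

### 2.1. Problem setting for data assimilation in a log-normal medium

Let $d\ge2$, $\gamma=e^W$ and $\mathcal Lu=-\nabla\cdot(\gamma\nabla u)$. The following assumption holds throughout.

**Assumption 2.1.** $W$ is a centred real Gaussian field on $\mathbb R^d$ such that, for some $\nu\in(0,1)$ and $C_*>0$,

$$
\mathbb E\,W(x)W(y)=\sum_{k\in\mathbb Z^d}c_ke^{ik\cdot(x-y)},\qquad 0\le c_k=c_{-k}\le C_*(1+|k|)^{-d-2\nu}.
$$

Almost surely $W$ is Hölder continuous of every order below $\nu$. No smallness is assumed. On a bounded set, a Matérn field of smoothness $\nu$ has the law of a periodic stationary field with this spectral decay [6, Section 2]. After a dilation, our results therefore apply to all Matérn fields on bounded domains. Smoother fields are included by decreasing $\nu$.

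Let $\Omega\subset\mathbb R^d$ be bounded, open and connected, and let $\omega,B\Subset\Omega$ be nonempty open sets. The medium is known, but the boundary values of the ground truth $u^\dagger$ are not. After subtracting the contribution of a known source, we have $\mathcal Lu^\dagger=0$. The data $D_N$ are

$$
y_i=u^\dagger(X_i)+\sigma\eta_i,\qquad i=1,\dots,N, \tag{2.1}
$$

together with the points $X_i$. Here $\sigma>0$ is fixed, $\eta_i\sim\mathcal N(0,1)$, the $X_i$ have a common density on $\omega$ that is bounded above and away from zero, and all these variables are independent. We want to recover $u^\dagger$ in $B$.

### 2.2. Almost sure stability

**Theorem 2.2.** *There are $\theta\in(0,1)$, depending only on $\omega$, $B$ and $\Omega$, and a random constant $C_W\ge1$ such that, almost surely, every $u\in H^1(\Omega)$ satisfies*

$$
\|u\|_{H^1(B)}\le C_W\big(\|u\|_{L^2(\omega)}+\|\mathcal Lu\|_{H^{-1}(\Omega)}\big)^{\theta}\,\|u\|_{H^1(\Omega)}^{1-\theta}. \tag{2.2}
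$$

*All moments of $\log C_W$ are finite. If $\omega=B_{r_1}$, $B=B_{r_2}$ and $\Omega\supset B_{r_3}$ for concentric balls with $r_1<r_2<r_3$, then (2.2) holds for every*

$$
0<\theta<\theta_*:=\frac{\log(r_3/r_2)}{\log(r_3/r_1)} .
$$

**Theorem 2.3.** *Almost surely the following holds. If $u\in H^1_{\rm loc}(\Omega)$ solves $\mathcal Lu=0$, and at some $x_0\in\Omega$ we have $\|u\|_{L^2(B_r(x_0))}=O(r^k)$ as $r\to0$ for every $k$, then $u=0$.*

The exceptional null set does not depend on $u$ or $x_0$. Estimate (2.2) has the form used for the Laplacian in [9], and its exponent depends on neither the roughness nor the variance of the medium. The number $\theta_*$ is the optimal exponent for harmonic functions on $B_{r_3}$ [10]. Since Assumption 2.1 allows $W=0$, it cannot be increased in general. We do not claim that it is optimal for each individual field, and we do not treat matrix-valued random coefficients.

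## 3. Posterior consistency with finite element discretization

In this section $\Omega$ is a Lipschitz polytope and $0<s<\min\{\nu,1/2\}$. For $g\in H^{1+s}(\Omega)$, let $\mathcal Sg$ solve $\mathcal Lu=0$ with $u=g$ on $\partial\Omega$. Let $\mathcal S_hg$ be its piecewise affine Galerkin approximation on a shape regular mesh of size $h$, with Scott–Zhang boundary values.

Let $\Pi$ be a centred Gaussian measure on $H^{1+s}(\Omega)$ with Cameron–Martin space $E$. With $\|v\|_N^2=N^{-1}\sum_iv(X_i)^2$, the discrete posterior is

$$
d\Pi_h(g\,|\,D_N)\propto\exp\Big(-\frac1{2\sigma^2}\sum_{i=1}^N\big(y_i-\mathcal S_hg(X_i)\big)^2\Big)\,d\Pi(g).
$$

Fix nonempty open sets $\omega_0\Subset\omega$ and $B\Subset B'\Subset\Omega$, and let $\theta$ be an exponent in Theorem 2.2 for $(\omega_0,B',\Omega)$. For concentric balls, every $\theta<\theta_*$ can be obtained in this way.

**Theorem 3.1.** *For almost every $W$ the following holds. Let $u^\dagger=\mathcal Sg^\dagger$ with $g^\dagger\in E$, let $h=h(N)\le N^{-1/(2s)}$, and let $M_N\to\infty$. Then, in probability with respect to the data,*

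$$
\Pi_h\big(\|\mathcal S_hg-u^\dagger\|_{L^2(B)}>M_NN^{-\theta/2}\,\big|\,D_N\big)\to0 .
$$

The roughness of the medium enters the mesh condition, which we have not optimized, but it does not enter the rate.

*Proof.* Constants may depend on $W$ and $g^\dagger$.

**Step 1.** Choose open sets $\omega_0\Subset\omega_1\Subset\dots\Subset\omega_d=\omega$ and a grid of cubes of side $r=N^{-1/(2d)}$. By Chernoff's bound, with probability tending to one, each grid cube inside $\omega$ contains at least $cNr^d$ sample points. We work on this event.

Let $\mathcal Lu=0$. On each cube meeting $\omega_i$, compare $u$ with its sampled values. By (A.1), for large $N$,

$$
\|u\|_{L^2(\omega_i)}\le C\|u\|_N+Cr\|u\|_{L^2(\omega_{i+1})},\qquad 0\le i<d .
$$

We iterate this inequality and apply (A.1) and (2.2) to obtain

$$
\|u\|_{L^\infty(B)}\le C\big(\|u\|_N+N^{-1/2}\|u\|_{H^1(\Omega)}\big)^\theta\|u\|_{H^1(\Omega)}^{1-\theta}. \tag{3.1}
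$$

**Step 2.** Let $\mathcal E=\mathcal S_h-\mathcal S$ and

$$
\rho(x)^2=\int|\mathcal Eg(x)|^2\,d\Pi(g)=\sup_{\|g\|_E\le1}|\mathcal Eg(x)|^2 .
$$

By (A.2), $\|\rho\|_{L^2(\Omega)}\le CN^{-1/2}$. Hence $K_N=1+N^{1/2}\|\rho\|_N$ is bounded in probability. Put

$$
|||g|||^2=\|g\|_E^2+N\sigma^{-2}\|\mathcal S_hg\|_N^2 .
$$

Then $\|\mathcal Sg\|_N\le CK_NN^{-1/2}|||g|||$, and (3.1) gives

$$
|\mathcal S_hg(x)|\le\rho_1(x)\,|||g|||,\qquad \rho_1(x)=CK_NN^{-\theta/2}+\rho(x),\qquad x\in B,\ g\in E. \tag{3.2}
$$

**Step 3.** The posterior is Gaussian with Cameron–Martin norm $|||\cdot|||$. By (3.2), the posterior variance of $\mathcal S_hg(x)$ is at most $\rho_1(x)^2$. The normal equations give the same bound for the variance of its posterior mean with respect to the noise. They also show that the noise average $\bar g$ of the posterior mean satisfies

$$
|||\bar g-g^\dagger|||^2\le\|g^\dagger\|_E^2+N\sigma^{-2}\|\mathcal Eg^\dagger\|_N^2\le CK_N^2 .
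$$

We add these three contributions, integrate over $B$, and use $|\mathcal Eg^\dagger|\le C\rho$. This gives

$$
\mathbb E^\eta\int\|\mathcal S_hg-u^\dagger\|_{L^2(B)}^2\,d\Pi_h(g\,|\,D_N)\le CK_N^4N^{-\theta}.
$$

Markov's inequality completes the proof. ∎

## 4. Carleman estimates in log-normal media

### 4.1. The main estimate

Let $\Lambda\ge1$ and $0<\delta\le1$. We call a real function $\varphi\in C^3(\mathcal O)$ a *$(\Lambda,\delta)$-weight* on the open set $\mathcal O$ if $\Lambda^{-1}\le|\nabla\varphi|\le\Lambda$, $|\nabla^2\varphi|+|\nabla^3\varphi|\le\Lambda$, and

$$
\varphi''(\xi,\xi)+\varphi''(\nabla\varphi,\nabla\varphi)\ge\delta\qquad\text{whenever }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi|. \tag{4.1}
$$

This is Hörmander's subellipticity condition for the Laplacian.

**Theorem 4.1.** *For each $\Lambda\ge1$ there are $C=C(d,\Lambda)$ and a random integer $n_0$, with finite moments of all orders, such that the following holds almost surely.*

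*Let $\tilde\gamma(x)=\gamma(x_0+x/j)$ with $x_0\in\mathbb R^d$ and an integer $j\ge1$. Let $n\ge n_0$ be an integer, and let $\varphi$ be a $(\Lambda,\delta)$-weight on $\mathcal O$ with $\delta\ge1/(\Lambda\log n)$. Let $u\in H^1(\mathbb R^d)$ have compact support at distance at least $1/\Lambda$ from $\mathbb R^d\setminus\mathcal O$, and let $-\nabla\cdot(\tilde\gamma\nabla u)=f_0-\nabla\cdot F$ in $\mathcal O$. Then*

$$
\delta^{1/2}\Big(n^{3/2}\|\tilde\gamma^{1/2}e^{n\varphi}u\|+n^{1/2}\|\tilde\gamma^{1/2}e^{n\varphi}\nabla u\|\Big)\le C\Big(\|\tilde\gamma^{-1/2}e^{n\varphi}f_0\|+n\|\tilde\gamma^{-1/2}e^{n\varphi}F\|\Big). \tag{4.2}
$$

Theorem 2.2 needs only $j=1$ and a fixed $\delta$. The uniformity in $j$ and $\delta$ is used for Theorem 2.3.

### 4.2. Approximate translation invariance of the conjugated operator

Fix $\Lambda$ and a large integer $\tau$. We work on the torus $\mathbb T_\tau=\mathbb R^d/2\pi\tau\mathbb Z^d$, whose frequencies are $\xi\in\tau^{-1}\mathbb Z^d$. Split $W(\cdot/\tau)=W^\flat+W^\sharp$ into its parts with $|\xi|\le1$ and $|\xi|>1$, and put $b=\frac12\nabla W^\flat$. For a real vector field $\beta$, let

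$$
\mathfrak a_\beta(v,w)=\int e^{W^\sharp}\big(\nabla v-(b+\beta)v\big)\cdot\overline{\big(\nabla w-(b-\beta)w\big)}\,dx .
$$

If $\beta=\nabla\Phi$, then

$$
\mathfrak a_\beta(v,w)=\int\gamma(x/\tau)\,\nabla\big(e^{-\Phi-W^\flat/2}v\big)\cdot\nabla\big(e^{\Phi-W^\flat/2}\bar w\big)\,dx. \tag{4.3}
$$

The map $J=(\langle D\rangle^{-1},\nabla\langle D\rangle^{-1})$ is an isometry from $L^2$ into $(L^2)^{1+d}$. We have $\mathfrak a_\beta(v,w)=\langle T_\beta\langle D\rangle v,\langle D\rangle w\rangle$ with the bounded operator

$$
T_\beta=J^*M_\beta J,\qquad M_\beta=e^{W^\sharp}\begin{pmatrix}|b|^2-|\beta|^2&-(b-\beta)^T\\-(b+\beta)&I\end{pmatrix}.
$$

In this subsection $\beta=e$ is a constant vector with $\Lambda^{-1}\le|e|\le\Lambda$, and we write $T=T_e$ and $M=M_e$. For $W=0$ the operator $T$ equals $p(D)$, where

$$
p(\xi)=\frac{(\xi+ie)\cdot(\xi+ie)}{1+|\xi|^2}.
$$

The zero set of $p$ is $\Sigma=\{\xi\perp e,\ |\xi|=|e|\}$, and

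$$
|p(\xi)|\ge c\min\{1,\operatorname{dist}(\xi,\Sigma)\},\qquad \nabla p=\frac{2(\xi+ie)}{1+|e|^2}\ \text{ on }\Sigma. \tag{4.4}
$$

For $m>0$ define

$$
\mathcal T=\begin{pmatrix}0&-T^*\\T&0\end{pmatrix},\qquad G_m=(m+\mathcal T)^{-1},\qquad R_m=mG_m=\begin{pmatrix}A&Z^*\\-Z&A'\end{pmatrix}.
$$

With $S=T/m$, the blocks are $A=(1+S^*S)^{-1}$, $A'=(1+SS^*)^{-1}$ and $Z=SA=A'S$. Since $\mathcal T$ is skew-adjoint, $\|R_m\|\le1$ and $\|\mathcal TG_m\|\le1$. From $1-A=Z^*S$ and $1-A'=ZS^*$ we get

$$
\|(1-A)v\|,\ \|Zv\|\le\|Tv\|/m,\qquad\|(1-A')v\|,\ \|Z^*v\|\le\|T^*v\|/m. \tag{4.5}
$$

We also record that

$$
\text{the lower left block of }\ R_m\begin{pmatrix}0&-V'\\V&0\end{pmatrix}R_m\ \text{ is }\ A'VA-ZV'Z. \tag{4.6}
$$

By stationarity, $\mathbb ER_m$ commutes with translations. Thus $\mathbb EA=a(D)$, $\mathbb EA'=a'(D)$ and $\mathbb EZ=z(D)$ are Fourier multipliers, with $0\le a,a'\le1$ and $|z|\le1$.

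Set $\varepsilon=\tau^{-\nu/4}$. We call a realization of $W$ *regular at $(\tau,e,m)$* if

$$
\|W^\sharp\|_\infty+\|b\|_\infty\le\varepsilon\qquad\text{and}\qquad\|R_m-\mathbb ER_m\|\le\varepsilon .
$$

Away from the origin, the convolution kernels of $J$ on $\mathbb R^d$ are $O(|x|^{-d}e^{-|x|/2})$. Schur's test gives $\|[f,J]\|\le C\operatorname{Lip}f$. It also gives $\|e^{-f}Je^f-J\|\le C\operatorname{Lip}f$ for real $f$ with $\operatorname{Lip}f\le1/4$. For a regular realization both bounds hold for $T$ and $T^*$ as well, and

$$
\|T-p(D)\|\le C\varepsilon,\qquad\|[f,T-p(D)]\|\le C\varepsilon\operatorname{Lip}f. \tag{4.7}
$$

**Proposition 4.2.** *There are $m_0=m_0(d,\Lambda)\in(0,1)$ and a random integer $\tau_0$, with finite moments of all orders, such that $W$ is regular at $(\tau,e,m)$ for all integers $\tau\ge\tau_0$, all $\Lambda^{-1}\le|e|\le\Lambda$ and all $m\in[\tau^{-1/2},m_0]$.*

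For the proof we write $X\prec Y$ if $(\mathbb E|X|^q)^{1/q}\le C_{q,\iota}\tau^\iota Y$ for all $q\ge1$ and $\iota>0$, uniformly in $\tau$, $e$ and the scales involved. This relation is preserved by products and by maxima over polynomially many terms. An event is *negligible* if its probability is $O(\tau^{-q})$ for every $q$.

The part of $W(\cdot/\tau)$ with $\kappa/2<|\xi|\le\kappa$ has pointwise variance at most $C(\tau\kappa)^{-2\nu}$. Summing (B.1) over dyadic $\kappa$ gives

$$
\|W^\sharp\|_\infty+\|b\|_\infty\prec\tau^{-\nu},\qquad e^{\|W^\sharp\|_\infty}\prec1,\qquad\|1_{|D|\le\kappa}\,b\|_\infty\prec\kappa(\tau\kappa)^{-\nu}\quad(\tau^{-1}\le\kappa\le1). \tag{4.8}
$$

The induction will propagate a bound on

$$
\Xi_m=\sup\big\{r^{-1}\|1_QJG_m\|:\ Q\text{ a cube of side }r\in[1,\tau^{1/2}]\big\},
$$

where $J$ acts on each of the two components. Always $\Xi_m\le1/m$. Since $G_m^*$ is conjugate to $G_m$ by $\operatorname{diag}(1,-1)$, replacing $G_m$ by $G_m^*$ does not change $\Xi_m$.

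**Lemma 4.3.** *Let $\kappa\ge1/\tau$, and let $\zeta$ be a centred real Gaussian field on $\mathbb T_\tau$ with covariance $\sum_{|\xi|\le\kappa}s_\xi e^{i\xi\cdot(x-y)}$, where $0\le s_\xi\le\varsigma^2(\tau\kappa)^{-d}$. Let $Y_1,Y_2$ be deterministic operators from $\mathbb C^k$ to $L^2(\mathbb T_\tau;\mathbb C^l)$. Suppose that $\|Y_i\|\le\alpha$, and that $\|1_QY_i\|\le\alpha'$ for all cubes $Q$ of side $1/\kappa$. Then*

$$
\big(\mathbb E\|Y_1^*\zeta Y_2\|^q\big)^{1/q}\le C(q+\log k)^{1/2}\varsigma\alpha\alpha' .
$$

*Proof.* Let $Q$ be a cube of side $r=1/\kappa$. Parseval's identity in $y$ gives

$$
(2\pi\tau)^{-d}\sum_\xi|\widehat{1_Q}(\xi)|^2\|Y_2^*e^{i\xi\cdot x}f\|^2=\int_{\mathbb T_\tau}\|Y_2^*1_{Q+y}f\|^2dy\le\alpha'^2r^d\|f\|^2 .
$$

Since $|\widehat{1_Q}(\xi)|\ge cr^d$ for $|\xi|\le\kappa$, it follows that

$$
\mathbb E\|Y_2^*\zeta f\|^2=\sum_\xi s_\xi\|Y_2^*e^{i\xi\cdot x}f\|^2\le C\varsigma^2\alpha'^2\|f\|^2 .
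$$

Taking $f=Y_1v$ shows that the Gaussian matrix $\Theta=Y_1^*\zeta Y_2$ satisfies $\|\mathbb E\Theta\Theta^*\|\le C(\varsigma\alpha\alpha')^2$. By symmetry the same holds for $\mathbb E\Theta^*\Theta$. Now apply (B.2). ∎

**Lemma 4.4.** *If $\tau^{-1/2}\le m\le1$ and $\Xi_m\prec1$, then $\|R_m-\mathbb ER_m\|\prec\tau^{-\nu/2}$.*

*Proof.* Let $\dot W$ be an independent copy of $W$, and let a dot denote the derivative in the direction $\dot W$. By (B.3), it suffices to prove

$$
m\|G_m\dot{\mathcal T}G_m\|\prec\tau^{-\nu/2}.
$$

We have $\dot M=\dot W^\sharp M+\sum_j\dot b_j\,\partial_{b_j}M$. Hence $\dot{\mathcal T}$ is a sum of $d+1$ terms $J^*\zeta\mathcal MJ$. Here $\zeta$ is one of the fields $\dot W^\sharp,\dot b_j$, and $\mathcal M$ is a matrix function that depends only on $W$ and $e$. By (4.8), $\|\mathcal M\|_\infty\prec1$ and $\|\dot{\mathcal T}\|\prec\tau^{-\nu}$. In particular, negligible events may be discarded.

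**Step 1.** We reduce to finite matrices. Outside a negligible event, $\|T-p(D)\|\le1/4$. Then $\|\mathcal Tv\|\ge\|v\|/4$ whenever $v$ has its frequencies in $\{|p|\ge1/2\}$, and such $v$ form a subspace of codimension at most $C\tau^d$. The spectral projection $\mathsf P=1_{|\mathcal T|<1/4}$ therefore has rank at most $C\tau^d$. Since $\|G_m(1-\mathsf P)\|\le4$,

$$
m\|G_m\dot{\mathcal T}G_m-\mathsf PG_m\dot{\mathcal T}G_m\mathsf P\|\le8\|\dot{\mathcal T}\|\prec\tau^{-\nu}.
$$

**Step 2.** It remains to bound $m\|Y_1^*\zeta Y_2\|$, where $Y_1=JG_m^*\mathsf P$ and $Y_2=\mathcal MJG_m\mathsf P$. Condition on $W$ and split $\zeta$ into dyadic pieces with $\kappa/2<|\xi|\le\kappa$. For $\kappa\ge m$, Lemma 4.3 applies with $\alpha\prec1/m$ and $\alpha'\prec\max\{1,1/\kappa\}$.

The pieces of $\dot W^\sharp$ have $\kappa\ge2$ and $\varsigma=C(\tau\kappa)^{-\nu}$. The pieces of $\dot b_j$ have $\kappa\le1$ and $\varsigma=C\kappa(\tau\kappa)^{-\nu}$. In both cases a piece contributes $\prec(\tau\kappa)^{-\nu}$, and the sum over $\kappa\ge m$ is $\prec(\tau m)^{-\nu}$.

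By (4.8), the remaining low frequency part of $\dot b_j$ has supremum $\prec m(\tau m)^{-\nu}$. Since $\|Y_i\|\prec1/m$, it also contributes $\prec(\tau m)^{-\nu}$. Finally, $\tau m\ge\tau^{1/2}$. ∎

The next lemma is deterministic. It is where the codimension of $\Sigma$ enters.

**Lemma 4.5.** *There is $m_0=m_0(d,\Lambda)\in(0,1)$ such that the following holds for large $\tau$. Let $W$ be regular at $(\tau,e,m)$, with $\tau^{-1/2}\le m\le m_0$. Then $|a-a'|\le2\varepsilon$. Moreover, for every cube $Q$ of side $r\in[1/m,\tau]$,*

$$
\|1_Qv\|\le Cr\log\tau\,\big(\|Tv\|+\varepsilon m\|v\|\big), \tag{4.9}
$$

*and the same estimate holds with $T^*$ in place of $T$.*

*Proof.* **Step 1.** The operator

$$
\mathcal P=\begin{pmatrix}A&Z^*\\Z&1-A'\end{pmatrix}
$$

is the orthogonal projection onto the graph of $S$, and $\|\mathcal P-\mathbb E\mathcal P\|\le\varepsilon$. The eigenvalues of the $2\times2$ symbol of $\mathbb E\mathcal P$ thus lie within $\varepsilon$ of $\{0,1\}$. Taking the trace, we see that $a(\xi)-a'(\xi)$ lies within $2\varepsilon$ of an integer.

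For a frequency $k$, (4.7) gives

$$
V_k:=e^{-ik\cdot x}Te^{ik\cdot x}-T=k\cdot\nabla p(D)+O(\varepsilon|k|+|k|^2). \tag{4.10}
$$

By the resolvent identity and regularity, $a$ and $a'$ change by at most $2\varepsilon+C/(\tau m)$ between neighbouring frequencies. The integer is therefore independent of $\xi$. From $TA=mZ$ and $T^*A'=mZ^*$ we obtain

$$
|p|\,a,\ |p|\,a'\le m+C\varepsilon. \tag{4.11}
$$

Since $p(0)=-|e|^2$, both $a(0)$ and $a'(0)$ are below $1/4$ if $m_0$ is small. So the integer is zero.

**Step 2.** Put $\Upsilon=1-a+|z|$, and let $\mathcal U_t$ be the set of frequencies where $\Upsilon\le t$. We claim that for every ball $\mathcal B$ of radius $1/r$,

$$
\#(\mathcal U_t\cap\mathcal B)\le C(tmr)^2(\tau/r)^d,\qquad t\ge\varepsilon. \tag{4.12}
$$

Let $t_0=t_0(d,\Lambda)$ be small. For $t\ge t_0$ the claim is trivial, because $mr\ge1$. Suppose that $t<t_0$, and let $\xi,\xi+k\in\mathcal U_t$ with $|k|\le t_0m$. The resolvent identity and (4.6) give

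$$
m\big(e^{-ik\cdot x}Ze^{ik\cdot x}-Z\big)=A'V_kA-ZV_k^*Z+O(|k|^2/m).
$$

Replace $A,A',Z$ by their expectations, use (4.10), and take the diagonal matrix element at $\xi$. There $a,a'=1+O(t_0)$ and $z=O(t_0)$, so

$$
m\big(z(\xi+k)-z(\xi)\big)=k\cdot\nabla p(\xi)+O(t_0|k|+\varepsilon m).
$$

Consequently

$$
|k\cdot\nabla p(\xi)|\le Ct_0|k|+Ctm. \tag{4.13}
$$

Divide $\mathcal B$ into a bounded number of pieces of diameter at most $t_0m$. By (4.4) and (4.11), a piece that meets $\mathcal U_t$ lies within $C(m+\varepsilon)$ of a point of $\Sigma$. At that point the real and imaginary parts of $\nabla p$ are orthogonal and have length at least $c$. Hence there is a coordinate two-plane such that $|k\cdot\nabla p(\xi)|\ge c|k|$ for all $k$ in that plane and all $\xi$ in the piece.

For small $t_0$, (4.13) now forces $|k|\le Ctm$ for such $k$. Since $tm\tau\ge1$, each translate of the plane contains at most $C(tm\tau)^2$ points of $\mathcal U_t$ in the piece. At most $C(\tau/r)^{d-2}$ lattice translates meet $\mathcal B$. This proves (4.12).

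**Step 3.** By periodizing a fixed band-limited function at scale $r$, we obtain $\psi\ge1_Q$ with frequencies in $\{|\xi|\le1/r\}$ and Fourier coefficients bounded by $C(r/\tau)^d$. If $v$ has its frequencies in $\mathcal U_t$, Schur's test and (4.12) give

$$
\|1_Qv\|^2\le\int\psi|v|^2\le C(tmr)^2\|v\|^2 .
$$

Split a general $v$ according to the sets $\{\Upsilon\le\varepsilon\}$ and $\{2^{i-1}\varepsilon<\Upsilon\le2^i\varepsilon\}$, $i\ge1$. At most $C\log\tau$ of these are nonempty, so

$$
\|1_Qv\|\le Cmr\log\tau\,\|(\Upsilon(D)+\varepsilon)v\| .
$$

By (4.5), regularity and Step 1,

$$
\|\Upsilon(D)v\|\le\frac2m\min\{\|Tv\|,\|T^*v\|\}+C\varepsilon\|v\| .
$$

This proves both versions of (4.9). ∎

*Proof of Proposition 4.2.* **Step 1.** Suppose that $\Xi_m\prec1$ with $m\le m_0$, and let $\max\{\varepsilon m,\tau^{-1/2}\}\le m'\le m$. We show that $\Xi_{m'}\prec1$.

By Lemma 4.4 and (4.8), $W$ is regular at $(\tau,e,m)$ outside a negligible event. On that event we use $\Xi_{m'}\le\tau^{1/2}$. Now take a regular realization and a cube $Q$ of side $r\in[1,\tau^{1/2}]$. Let $Q'$ be the concentric cube of side $r'=\max\{r,1/m\}\log^2\tau$. Applying (4.9) to both components gives

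$$
\|1_{Q'}G_{m'}\|\le Cr'\log\tau\,\big(\|\mathcal TG_{m'}\|+\varepsilon m/m'\big)\le Cr'\log\tau .
$$

For $f=cm\operatorname{dist}(\cdot,Q)$ with small $c$, we have $\|e^{-f}\mathcal Te^f-\mathcal T\|\le m/2$. Thus $\|e^{-f}JG_me^f\|\le C/m$, and

$$
\|1_QJG_m(1-1_{Q'})\|\le Cm^{-1}e^{-c\log^2\tau}.
$$

We insert these bounds in $G_{m'}=G_m+(m-m')G_mG_{m'}$ and use $\|1_QJG_m\|\le\min\{r\Xi_m,1/m\}$. The result is

$$
\|1_QJG_{m'}\|\le\min\{r\Xi_m,1/m\}\,(1+Cmr'\log\tau)+1\le Cr(1+\Xi_m)\log^3\tau .
$$

Hence $\Xi_{m'}\prec1$.

**Step 2.** We start from $\Xi_{m_0}\le1/m_0$. At most $\lceil2/\nu\rceil$ applications of Step 1 give $\Xi_m\prec1$ for all $m\in[\tau^{-1/2},m_0]$, so Lemma 4.4 applies in this whole range. The map $(e,m)\mapsto R_m$ has Lipschitz constant $\prec\tau^{1/2}$. A net of spacing $1/\tau$ therefore yields

$$
\sup_{e,m}\|R_m-\mathbb ER_m\|\prec\tau^{-\nu/2}.
$$

Together with (4.8), this shows that failure of regularity for some $(e,m)$ is a negligible event. Summing its probability over $\tau$ proves the proposition. ∎

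### 4.3. Proof of Theorem 4.1 and Theorem 2.2

We first prove the estimate on balls of radius $\rho=n^{1/2}\log n$ in $\mathbb T_\tau$.

**Lemma 4.6.** *Let $n$ be large, let $\tau\ge\max\{n,\tau_0\}$, and let $1/(\Lambda\log n)\le\delta\le1$. Suppose that on $B_\rho(x_c)$*

$$
|\beta(x)-e-n^{-1}\mathsf H(x-x_c)|\le\Lambda\rho^2/n^2 .
$$

*Here $\Lambda^{-1}\le|e|\le\Lambda$, and $\mathsf H$ is real and symmetric, with $|\mathsf H|\le\Lambda$ and $\mathsf H(\xi,\xi)+\mathsf H(e,e)\ge\delta$ on $\Sigma$. Then every $v\in H^1$ supported in this ball satisfies*

$$
\sup_{\|w\|_{H^1}=1}|\mathfrak a_\beta(v,w)|\ge c(d,\Lambda)\,(\delta/n)^{1/2}\|v\|_{H^1}.
$$

*Proof.* In this proof $o(1)$ denotes a number or vector of size $O(n^{-c})$, with $c=c(\nu)>0$. Put $f=\langle D\rangle v$ and normalize $\|f\|=1$. The supremum equals $\|T_\beta f\|$, and we may assume that it is at most $n^{-1/2}$. We use regularity at

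$$
m=n^{-1/2+\nu/16}\in[\tau^{-1/2},m_0],
$$

and recall that $\varepsilon\le n^{-\nu/4}$.

**Step 1.** Let $y(x)$ be $n^{-1}\mathsf H(x-x_c)$ multiplied by a cutoff that equals one on $B_{2\rho}(x_c)$ and vanishes outside $B_{3\rho}(x_c)$. Then

$$
|y|\le Cn^{-1/2}\log n,\qquad|\nabla y|\le Cn^{-1},\qquad|\nabla^2y|\le Cn^{-3/2}.
$$

Define

$$
p_j(\xi)=\frac{\partial p}{\partial e_j}=\frac{2i(\xi_j+ie_j)}{1+|\xi|^2},\qquad\ell=\sum_jy_j\,p_j(D).
$$

The function $Jf=(v,\nabla v)$ is supported in $B_\rho(x_c)$. We expand $M_\beta$ there around $\beta=e$ and commute $y_j$ with $J^*$, which gives

$$
T_\beta f=Tf+\ell f+n^{-1/2}o(1).
$$

In particular $\|Tf\|\le Cn^{-1/2}\log n$. By (4.5), (4.7) and Lemma 4.5,

$$
Af=f+o(1),\qquad A'f=f+o(1),\qquad Zf=o(1),\qquad p(D)f=o(1). \tag{4.14}
$$

By regularity, $A$, $A'$ and $Z$ commute with bounded Fourier multipliers up to $O(\varepsilon)$. Also $[y_j,R_m]=-m^{-1}R_m[y_j,\mathcal T]R_m$ has norm at most $C/(nm)$. Thus $A'\ell f=\ell f+n^{-1/2}o(1)$. Since $A'T=mZ$ and $\|A'\|\le1$, the operator $\Gamma=mZ+\ell$ satisfies

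$$
\|T_\beta f\|\ge\|A'T_\beta f\|\ge\|\Gamma f\|-n^{-1/2}o(1). \tag{4.15}
$$

**Step 2.** We have $\|\Gamma f\|^2\ge\langle[\Gamma^*,\Gamma]f,f\rangle$, and

$$
\langle[\Gamma^*,\Gamma]f,f\rangle=m^2\langle[Z^*,Z]f,f\rangle+2\operatorname{Re}\langle[\ell^*,mZ]f,f\rangle+\langle[\ell^*,\ell]f,f\rangle .
$$

The first term is $O(\varepsilon m^2)=n^{-1}o(1)$, because $Z$ is within $\varepsilon$ of the normal operator $z(D)$. The operators $p(D)-1$ and $p_j(D)$ have integrable kernels with exponential decay. Hence $[y_j,p_k(D)]=O(1/n)$, and the last term is $O(n^{-3/2}\log n)$.

For the middle term, (4.6) gives

$$
[\ell^*,mZ]=\sum_jp_j(D)^*\big(A'[y_j,T]A-Z[y_j,T^*]Z\big)+O(\varepsilon mn^{-1/2}\log n).
$$

By (4.7) and Taylor's formula in the kernel of $p(D)-1$,

$$
[y_j,T]=i\sum_k(\partial_kp)(D)\,\partial_ky_j+O(\varepsilon n^{-1}+n^{-3/2}).
$$

Since $f=J^*Jf$ and $\partial_ky_j=n^{-1}\mathsf H_{jk}$ on the support of $Jf$, we have $(\partial_ky_j)f=n^{-1}\mathsf H_{jk}f+O(n^{-3/2})$. Combining these formulas with (4.14) yields

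$$
n\|\Gamma f\|^2\ge\langle\mathfrak h(D)f,f\rangle-o(1),\qquad\mathfrak h=2\operatorname{Re}\Big(i\sum_{j,k}\mathsf H_{jk}\,\overline{p_j}\,\partial_kp\Big).
$$

On $\Sigma$ we have $p_j=i\partial_jp$, so there

$$
\mathfrak h(\xi)=\frac{8\big(\mathsf H(\xi,\xi)+\mathsf H(e,e)\big)}{(1+|e|^2)^2}\ge c\delta .
$$

The function $\mathfrak h$ is bounded and Lipschitz, so (4.4) gives $\mathfrak h\ge c\delta-C|p|$ everywhere. By (4.14), $n\|\Gamma f\|^2\ge c\delta-o(1)$. Since $\delta\ge1/(\Lambda\log n)$, the lemma follows from (4.15). ∎

*Proof of Theorem 4.1.* Let $n_0$ be the maximum of $\tau_0$ and a large deterministic integer. Dilate by the factor $n$ and put $\tau=jn$. After a translation the coefficient becomes $\gamma(\cdot/\tau)$. In the new variables let $\Phi$ denote the function $n\varphi$, and put

$$
\beta=\nabla\Phi,\qquad v=e^{\Phi+W^\flat/2}u,\qquad\mathcal F=e^{\Phi-W^\flat/2}\big(n^{-2}|f_0|+n^{-1}|F|\big).
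$$

By (4.3), $|\mathfrak a_\beta(v,w)|\le C\int\mathcal F\,(|w|+|\nabla w|)$ for test functions supported in the dilated set $\mathcal O$.

Take a partition $\sum_i\chi_i^2=1$ on $\mathbb R^d$, subordinate to balls $B^i$ of radius $\rho$ with bounded overlap, such that $|\nabla\chi_i|\le C/\rho$. Each ball meeting the support of $v$ lies in the dilated set $\mathcal O$ and embeds in $\mathbb T_\tau$. By Taylor's formula and (4.1), Lemma 4.6 applies on it. Moreover,

$$
|\mathfrak a_\beta(\chi_iv,w)-\mathfrak a_\beta(v,\chi_iw)|\le C\rho^{-1}\|v\|_{H^1(B^i)}\|w\|_{H^1}.
$$

We apply the lemma to each $\chi_iv$, square and sum, and obtain

$$
\frac\delta n\|v\|_{H^1}^2\le C\|\mathcal F\|^2+\frac C{n\log^2n}\|v\|_{H^1}^2 .
$$

The last term is absorbed for large $n$. Since $|W^\sharp|\le1$ and $|b|\le1$, returning to the original variables gives (4.2). ∎

*Proof of Theorem 2.2.* We work on the event where Theorem 4.1 holds for all integers $\Lambda$.

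**Step 1.** Let $\mathcal Lu=0$ in $B_{r_3}$, and take the centre of the balls as origin. For $\varphi=\psi(-\log|x|)$, the left-hand side of (4.1) equals

$$
|\nabla\varphi|^2\,|x|^{-2}\,\psi''. \tag{4.16}
$$

For small $\kappa>0$, the function $\varphi=-\log|x|+\kappa\log^2|x|$ is therefore a radially decreasing $(\Lambda,1/\Lambda)$-weight on $\{r_1/2<|x|<2r_3\}$, for some large $\Lambda$.

Let $\chi$ be a cutoff that equals one for $r_1-\kappa\le|x|\le r_3-2\kappa$ and is supported in $\{r_1-2\kappa<|x|<r_3-\kappa\}$. Then

$$
\mathcal L(\chi u)=-\gamma\nabla\chi\cdot\nabla u-\nabla\cdot(\gamma u\nabla\chi). \tag{4.17}
$$

Theorem 4.1 and Caccioppoli's inequality give, for $n\ge n_0$,

$$
\|u\|_{L^2(B_{r_2})}\le Ce^{C\|W\|_\infty}\big(e^{n\alpha_1}\|u\|_{L^2(B_{r_1})}+e^{-n\alpha_2}\|u\|_{L^2(B_{r_3})}\big),
$$

where $\alpha_1=\varphi(r_1-2\kappa)-\varphi(r_2)$ and $\alpha_2=\varphi(r_2)-\varphi(r_3-2\kappa)$. If $u=0$ on $B_{r_1}$, we let $n\to\infty$. Otherwise we take

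$$
n=n_0+\Big\lceil\frac1{\alpha_1+\alpha_2}\log\frac{\|u\|_{L^2(B_{r_3})}}{\|u\|_{L^2(B_{r_1})}}\Big\rceil .
$$

In both cases

$$
\|u\|_{L^2(B_{r_2})}\le e^{C(n_0+\|W\|_\infty)}\|u\|_{L^2(B_{r_1})}^\theta\|u\|_{L^2(B_{r_3})}^{1-\theta},\qquad\theta=\frac{\alpha_2}{\alpha_1+\alpha_2}. \tag{4.18}
$$

As $\kappa\to0$, this exponent tends to $\theta_*$.

**Step 2.** For general sets, iterate (4.18) along finitely many chains of balls that join $\omega$ to a neighbourhood of $\overline B$, as in [2]. The chains depend only on the geometry. Caccioppoli's inequality then gives (2.2) when $\mathcal Lu=0$. For concentric balls it suffices to use (4.18) once, with a slightly larger $r_2$.

For general $u$, subtract the function $u_1\in H_0^1(\Omega)$ with $\mathcal Lu_1=\mathcal Lu$. It satisfies

$$
\|u_1\|_{H^1(\Omega)}\le Ce^{\|W\|_\infty}\|\mathcal Lu\|_{H^{-1}(\Omega)}\le Ce^{2\|W\|_\infty}\|u\|_{H^1(\Omega)},
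$$

and (2.2) follows. The moments of $\log C_W$ are finite because those of $n_0$ and $\|W\|_\infty$ are. ∎

## Appendix A. Elliptic and finite element inequalities

The constants in this appendix depend on $W$.

(1) *Interior estimate* [13, Theorems 8.17 and 8.32]. Since $\gamma$ is positive and Hölder continuous, every solution of $\mathcal Lu=0$ in $\mathcal O$ satisfies

$$
\|u\|_{W^{1,\infty}(\mathcal O')}\le C\|u\|_{L^2(\mathcal O)},\qquad\mathcal O'\Subset\mathcal O. \tag{A.1}
$$

(2) *Galerkin error.* Let $\Omega$ be a bounded Lipschitz domain, and let $\gamma\in C^{s'}(\overline\Omega)$ with $0<s<s'\le1/2$. By Nečas's theorem [16, Section 9.1], the solution in $H_0^1(\Omega)$ with a right-hand side in $H^{s-1}(\Omega)$ belongs to $H^{1+s}(\Omega)$, with the corresponding bound. Hence $\mathcal S$ is bounded on $H^{1+s}(\Omega)$. Céa's lemma and the Scott–Zhang interpolant [26] give

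$$
\|\mathcal Sg-\mathcal S_hg\|_{H^1(\Omega)}\le Ch^s\|g\|_{H^{1+s}(\Omega)}. \tag{A.2}
$$

## Appendix B. Probability inequalities

Let $q\ge1$.

(1) A centred Gaussian trigonometric polynomial $\zeta$ of degree at most $k$ and pointwise variance at most $\varsigma^2$ satisfies

$$
(\mathbb E\|\zeta\|_\infty^q)^{1/q}\le C\varsigma\big(q+\log(2+k)\big)^{1/2}. \tag{B.1}
$$

Indeed, by Bernstein's inequality its supremum is at most twice its maximum over $C(1+k)^d$ points.

(2) A centred Gaussian $k\times k$ matrix $\Theta$, with arbitrarily correlated entries, satisfies

$$
(\mathbb E\|\Theta\|^q)^{1/q}\le C(q+\log k)^{1/2}\max\{\|\mathbb E\Theta\Theta^*\|,\|\mathbb E\Theta^*\Theta\|\}^{1/2}. \tag{B.2}
$$

This follows by integrating the tail bound in [28, Theorem 4.1.1].

(3) Let $W,\dot W$ be independent copies of a centred Gaussian vector in a separable Banach space, and let $F$ be a bounded $C^1$ map into a Banach space. The Maurey–Pisier inequality [24] states that

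$$
\big(\mathbb E\|F(W)-\mathbb EF(W)\|^q\big)^{1/q}\le\frac\pi2\big(\mathbb E\|F'(W)\dot W\|^q\big)^{1/q}. \tag{B.3}
$$

It follows from Jensen's inequality after differentiating $F(W\cos\vartheta+\dot W\sin\vartheta)$ for $\vartheta\in[0,\pi/2]$. We apply it on the space of continuous periodic functions.

## Appendix C. Proof of Theorem 2.3

Constants may depend on $W$, but not on $n$. After replacing $\gamma$ by $\gamma(x_0+\cdot/j)$, we may assume that $u$ solves the equation in $B_2$ and vanishes to infinite order at the origin. By Caccioppoli's inequality, so does $\nabla u$.

Put $t=-\log|x|$ and $t_n=\lceil(4/\nu)\log n\rceil$. Since $\gamma\in C^{\nu/2}$,

$$
|\gamma(x)-\gamma(0)|\le Cn^{-2}\qquad\text{for }t\ge t_n-1. \tag{C.1}
$$

Choose $\psi\in C^{1,1}(\mathbb R)$ with $\psi'=n+\frac12$ for $t\le-2$, with $\psi''=n/\log n$ on $(-2,t_*)$, and with $\psi''=0$ for $t>t_*$. Here $t_*\in[t_n+3,t_n+4]$ is chosen so that $\psi'(t_*)\in\mathbb Z+\frac12$. Then

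$$
n\le\psi'\le Cn,\qquad\psi''+\operatorname{dist}(\psi',\mathbb Z)^2\ge\tfrac14 .
$$

Define

$$
\|w\|_\psi^2=\int e^{2\psi}|w|^2|x|^{-d}dx,\qquad[w]^2=\|w\|_\psi^2+n^{-2}\big\||x|\nabla w\big\|_\psi^2 .
$$

We write $[w]_I$ for the same norm over $\{t\in I\}$. By the infinite order of vanishing, $[u]_{(0,\infty)}<\infty$.

**Step 1.** We show that if $[w]<\infty$ and $-\Delta w=f_0-\nabla\cdot F$ in $\mathbb R^d\setminus\{0\}$, then

$$
[w]\le Cn\mathcal R,\qquad\mathcal R:=n^{-2}\big\||x|^2f_0\big\|_\psi+n^{-1}\big\||x|F\big\|_\psi. \tag{C.2}
$$

On spherical harmonics of degree $k$, the operator $|x|^2\Delta$ equals $(\partial_t+k)(\partial_t-k-d+2)$. For $l\in\mathbb Z$ and $v\in H^1(\mathbb R)$, integration by parts gives

$$
\|e^\psi(\partial_t+l)e^{-\psi}v\|^2=\|v'\|^2+\int\big((l-\psi')^2+\psi''\big)|v|^2\,dt .
$$

This is at least $\frac14\|v\|^2$ for every $l$, and at least $n^2\|v\|^2$ for $l\le0$. Hence

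$$
\|w\|_\psi\le\frac2n\big\||x|^2\Delta w\big\|_\psi \tag{C.3}
$$

whenever $[w]$ and the right-hand side are finite.

For a large constant $K$, the operator $-\Delta+Kn^2|x|^{-2}$ is coercive in the norm $n[\,\cdot\,]$, as one sees by testing with $e^{2\psi}|x|^{2-d}w$. So there is $w_1$ with

$$
(-\Delta+Kn^2|x|^{-2})w_1=f_0-\nabla\cdot F,\qquad[w_1]\le C\mathcal R .
$$

Since $-|x|^2\Delta(w-w_1)=Kn^2w_1$, estimate (C.3) gives $\|w\|_\psi\le Cn\mathcal R$. Coercivity applied to $w$ gives $[w]\le C(\mathcal R+\|w\|_\psi)$, and (C.2) follows.

**Step 2.** Apply (C.2) to $w=\chi u$, where $\chi=0$ for $t<t_n-\frac12$ and $\chi=1$ for $t>t_n+\frac12$. By (4.17), we may take

$$
\gamma(0)f_0=-\gamma\nabla\chi\cdot\nabla u,\qquad\gamma(0)F=\gamma u\nabla\chi-(\gamma-\gamma(0))\nabla w .
$$

By (C.1), the last term contributes at most $Cn^{-1}[w]$ and is absorbed. Therefore

$$
[u]_{(t_n+1/2,\infty)}\le C[u]_{(t_n-1/2,\,t_n+1/2)}. \tag{C.4}
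$$

**Step 3.** For an integer $1\le i\le t_n$, dilate the annulus $\{|t-i|<2\}$ by the factor $\lceil e^i\rceil$. By (4.16), $\psi/n$ becomes a $(\Lambda,1/(\Lambda\log n))$-weight there, with $\Lambda$ independent of $n$ and $i$. Apply Theorem 4.1 to $u$ multiplied by a cutoff that equals one for $|t-i|\le\frac12$ and is supported in $\{|t-i|<1\}$. With (4.17), this gives

$$
[u]_{(i-1/2,\,i+1/2)}\le C\Big(\frac{\log n}n\Big)^{1/2}[u]_{(i-1,\,i+1)} .
$$

We square, sum over $i$ and use (C.4), and obtain

$$
[u]_{(1/2,\infty)}\le C\Big(\frac{\log n}n\Big)^{1/2}[u]_{(0,\infty)} .
$$

For large $n$ this implies $[u]_{(1/2,\infty)}\le[u]_{(0,1/2)}$. Since $\psi(1)-\psi(\frac12)\ge n/2$, letting $n\to\infty$ shows that $u=0$ for $t>1$. Thus $u$ vanishes on a ball, and (4.18) gives $u=0$ in $\Omega$. ∎
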